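\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ed}{\mathcal{E}^{\dagger}}
\newcommand{\Es}{\mathcal{E}^{sep}}
\newcommand{\Et}{\widetilde{\mathcal{E}}}
\newcommand{\Etd}{\widetilde{\mathcal{E}}^{\dagger}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
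\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Ramification and genus growth]{Ramification filtration and genus growth in non-ordinary $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ramification filtration, $F$-isocrystal, $p$-adic Lie tower, genus}
\subjclass[2020]{11S15, 14F30, 11R58}

\begin{abstract}
Let $M$ be an overconvergent $F$-isocrystal over a local field of characteristic $p$, of any rank and with any slopes. The inertia group acts on the graded pieces of its slope filtration through a $p$-adic Lie group $G$. We prove that the ramification filtration of $G$ is eventually self-similar. Its breaks form finitely many sequences $ap^{Nm}+b$, and its members come from finitely many lattices in the Lie algebra of $G$ by iterating one weighted dilation. As a consequence, in the tower of global function fields cut out by the $p$-adic \'etale cohomology of an arbitrary smooth proper variety, the genera satisfy $g_{Nm+j}=P_j(p^m)$ for $m\gg 0$, where $P_0,\dots,P_{N-1}$ are polynomials. This proves the periodic genus stability predicted by Kramer-Miller and Wan for non-ordinary towers.
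\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a global function field of characteristic $p$, and let $\rho$ be a continuous, finitely ramified representation of its absolute Galois group in $\GL_r(\Z_p)$. The reductions of $\rho$ modulo $p^n$ cut out a tower of function fields. Their genera $g_n$ are governed by the position of the ramification subgroups inside the image of $\rho$. Over a $p$-adic field this position is described by Sen's theorem \cite{Sen}. In characteristic $p$ there is no general law: already in a $\Z_p$-tower the genus can grow arbitrarily fast, cf.\,\cite{KW}.

Representations of geometric origin are expected to behave much better. Igusa \cite{Ig} computed the ramification of the $p$-power division points of an elliptic curve at a supersingular point. Gross \cite{Gr} and Chai \cite{Ch} studied the same question for deformations of one-dimensional formal groups. Wan \cite[Conj.\,5.2]{Wa} conjectured that $g_n$ is eventually a polynomial in $p^n$ if $\rho$ comes from the $p$-adic \'etale cohomology of an ordinary smooth proper variety. For an arbitrary smooth proper variety he predicted, following a suggestion of Kramer-Miller, that $g_n$ is given by several polynomials, one for each residue class of $n$ modulo a suitable integer, cf.\,\cite[Sect.\,1 and 5]{Wa}.

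The closest earlier results are due to Kramer-Miller. In \cite{KM1} he related upper bounds for ramification to the logarithmic decay of $F$-isocrystals. In \cite[Theorems 1.2 and 1.5]{KM2} he considered the determinants of the steps of the slope filtration of an overconvergent $F$-isocrystal. He bounded the breaks of these characters from above. When the isocrystal is irreducible and its slopes are integers, he proved periodic formulas for the breaks and for the genus. These formulas leave open the case of non-integral slopes, even in rank one. For recent work on local monodromy in the setting of Shimura varieties cf.\,\cite{Bh}.

In this paper we prove the periodic formula for all ranks and all slopes. It follows from an exact description of the ramification subgroups $G^{(v)}$, $v\gg 0$, of the local monodromy group $G$. Non-integral slopes bring in several scales at once: the Lie algebra of $G$ is a sum of subspaces with rational weights $s\in(0,1]$, and along the subspace of weight $s$ the group $G^{(v)}$ has $p$-adic size about $v^{-s}$. We separate these scales by means of the Tannakian group of the isocrystal. Then we show that, after rescaling, the filtration repeats itself exactly.

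Our tool is the connection. The group $G^{(v)}$ is the monodromy of the Taylor series of horizontal sections on a small disc, whose radius depends on $v$. Up to negligible terms, the Taylor coefficients which matter at the $n$-th step have the form $\sum g_a\sigma^n(x_a)$, where $\sigma$ is a Frobenius and $g_a,x_a$ do not depend on $n$. The valuations of such sums can be computed exactly.

The description of ramification by discs goes back to Deligne \cite{De} and Abbes--Saito \cite{AS}. Abrashkin \cite{Ab} recovered ramification subgroups from the connection on an \'etale $\phi$-module under a nilpotency condition, and formula \eqref{E2.4} below extends his expansion of that connection to the whole Taylor series. We also use de Jong's reverse slope filtration \cite{dJ}, and arguments close to those of \cite{CT, DA, DK, Ts2}, which are indicated where they occur.

\section{Statement of the main results}\label{S1}

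\subsection{General notation}\label{S1.1}
The prime $p$ is arbitrary. Let $K=k((t))$ with $k$ finite of characteristic $p$. Let $K^{sep}\subset\bar K\subset\CC$ be a separable closure, an algebraic closure and its completion, with valuation $\ord$ such that $\ord t=1$. We write $\Gamma_K^{(v)}$, $v>0$, for the ramification subgroups of $\Gamma_K=\operatorname{Gal}(K^{sep}/K)$ in the upper numbering \cite{Se}. If $G$ is a quotient of the inertia group, $G^{(v)}$ is the image of $\Gamma_K^{(v)}$. A number $v>0$ is a \emph{break} of $G$ if $G^{(v')}\ne G^{(v)}$ for all $v'>v$. The $p$-adic absolute value is $|\cdot|$, with $|p|=1/p$. A subscript such as $M_R$ denotes extension of scalars.

\subsection{Rings of periods}\label{S1.2}
Let $\OO$ be the $p$-adic completion of $W(k)((t))$, embedded into $W(\bar K)$ by $t\mapsto[t]$. Let $\OO^{sep}\subset W(\bar K)$ be the completion of its maximal unramified extension. Inverting $p$ in $\OO\subset\OO^{sep}\subset W(\bar K)$ gives fields $\E\subset\Es\subset\Et$. They carry the Witt vector Frobenius $\sigma_0$. The first two also carry the derivation $\partial=t\,d/dt$.

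For $x=\sum_l p^l[x_l]\in W(\CC)[1/p]$ define its \emph{size} $\|x\|$, and the numbers $\|x\|_m$, by
$$\|x\|=\max\big(0,\ \max_{l<0}(-\ord x_l)\big),\qquad \|x\|_m=\|p^{-m}x\|.$$
For a matrix we take the maximum over its entries. If $a\geqslant 0$ is rational, then $\|x\|\leqslant a$ iff $x\in W(\CC)+[t^{-a}]W(O_{\CC})[1/p]$. So the size depends only on $x$ modulo $W(\CC)$, satisfies the ultrametric inequality, and $\|\sigma_0x\|=p\|x\|$. Moreover,
\begin{equation}\label{E1.1}
\|xy\|\leqslant\|x\|+\|y\|_m\quad\text{if } x\in p^{-m}W(\CC),\ y\in W(\CC).
\end{equation}
Suppose $k'/k$ is finite, $\pi\in\bar K^*$ has $\ord\pi>0$, and $x\in W(k')(([\pi]))$. Then $\|x\|_m=a\cdot\ord\pi$, where $a$ is the order of the pole of $x$ modulo $p^m$. Indeed, if $a>0$ then $[\pi]^ax$ gives an element of $W_m(O_\CC)$ with non-zero image in $W_m(\bar k)$.

The elements of $\Et$ with $\|x\|_m=O(m)$ form a subfield $\Etd$. The field $\Ed=\E\cap\Etd$ is the bounded Robba ring.

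\subsection{The Galois module $V(M)$}\label{S1.3}
An \emph{overconvergent $F$-isocrystal} over $K$ is a finite-dimensional $\Ed$-space $M$ with two operators. The first is a $\sigma_0$-linear map $\phi_0$ whose image spans $M$. The second is an additive map $\nabla$ which satisfies the Leibniz rule over $\partial$ and the relation $\nabla\phi_0=p\phi_0\nabla$. The \emph{slopes} of $M$ are the Dieudonn\'e--Manin slopes of $M_{\Et}$.

Choose $q=p^h$ such that $k\subset\F_q$ and all slopes lie in $\frac1h\Z$. An unramified extension does not change the ramification filtration, so we assume from now on that $k=\F_q$. Put $E=W(k)[1/p]$, $\sigma=\sigma_0^h$, $\phi=\phi_0^h$ and
$$V^\mu(M)=\{x\in M_{\Et}\mid \phi x=p^\mu x\},\qquad V(M)=\bigoplus_{\mu\in\Z}V^\mu(M).$$
Then $V(M)$ is a graded $E$-linear representation of $\Gamma_K$, and $V(M)\otimes_E\Et=M_{\Et}$. It contains the unit-root representation $(M_{\Et})^{\phi_0=1}$.

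\subsection{The first main result: the local case}\label{S1.4}

\begin{Thm}\label{T1.1}
Let $G$ be the image of the inertia group in $\operatorname{Aut}V(M)$, or a quotient of this image by a closed normal subgroup. Suppose that its $\Q_p$-Lie algebra $\g$ is non-zero. Then all groups $G^{(v)}$ are open, and there are
\begin{itemize}
\item[--] a decomposition $\g=\g_1\oplus\dots\oplus\g_h$, with $\theta$ denoting the operator which acts on $\g_i$ as $p^i$,
\item[--] integers $N,\ell,m_0\geqslant 1$ and lattices $\Lambda_1\supsetneq\dots\supsetneq\Lambda_\ell\supsetneq\theta^N\Lambda_1$ in $\g$,
\item[--] rational numbers $a_j>0$ and $b_j$, $1\leqslant j\leqslant\ell$,
\end{itemize}
with the following property. Apart from finitely many initial ones, the breaks of $G$ are exactly the numbers
$$v_{m,j}=a_jq^{Nm}+b_j,\qquad m\geqslant m_0,\quad 1\leqslant j\leqslant\ell,$$
which increase with the lexicographic order of $(m,j)$, and
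$$G^{(v_{m,j})}=\exp(\theta^{Nm}\Lambda_j).$$
If $\g_i\ne0$ then $i/h$ is a difference of two slopes of $M$.
\end{Thm}

We call the numbers $i/h$, taken with multiplicities $\dim\g_i$, the \emph{weights} of $G$. They are determined in Remark \ref{R4.1}.

\begin{Cor}\label{C1.2}
Suppose $G$ is embedded into $\GL_r(\Z_p)$ and $s$ is its smallest weight. Then for $n\gg0$ the largest break of the image of $G$ modulo $p^n$ equals $a(n)p^{n/s}+b(n)$, where $a(n)>0$ and $b(n)$ are periodic.
\end{Cor}

\subsection{The second main result: the global case}\label{S1.5}
Let $\mathcal X$ be a smooth proper variety over a global function field $F$ of characteristic $p$. Let $\rho:\Gamma_F\to\GL_r(\Z_p)$ be given by a lattice in a subquotient of $H^*_{\text{\'et}}(\mathcal X_{\bar F},\Q_p)$ or of its dual. Let $g_n$ be the genus of the fixed field of $\Ker(\rho\bmod p^n)$.

Let $D$ be the dimension of the image under $\rho$ of the absolute Galois group of $F\bar{\F}_p$. For a place $x$ of $F\bar{\F}_p$, let $d_x$ be the dimension of the image of its inertia group. Theorem \ref{T1.1} applies to this image if $d_x>0$, cf.\,Sect.\,\ref{S5}. Denote its weights by $s_{x,1},\dots,s_{x,d_x}$ and put
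$$\eta_x(s)=\sum_{l}\max(0,\,1-s_{x,l}/s).$$

\begin{Thm}\label{T1.3}
There are $N\geqslant1$ and polynomials $P_0,\dots,P_{N-1}$ with rational coefficients such that
$$g_{Nm+j}=P_j(p^m)\quad\text{for }0\leqslant j<N\text{ and all }m\gg0.$$
More precisely, for $n\gg0$ the number $g_n-1$ is a linear combination, with periodic coefficients, of the functions $p^{\alpha n}$ with
$$\alpha\in\{D,\ \ D-d_x,\ \ D-\eta_x(s),\ \ D-\eta_x(s)+1/s\}.$$
Here $x$ runs over the places with $d_x>0$, and $s$ over the weights at $x$. If there are such places and $s_0$ is the smallest of all weights, then $g_np^{-(D+1/s_0)n}$ lies between two positive constants for $n\gg0$.
\end{Thm}

In particular, the series $\sum_n g_nT^n$ is a rational function. The theorem applies, for example, to the separable $p^n$-division fields of an abelian variety of any $p$-rank.

\begin{remark}
If all slopes are integers, e.g.\ if $\mathcal X$ is ordinary, then all weights equal $1$. So $g_n$ is a polynomial in $p^n$ of degree at most $D+1$ with periodic coefficients. We do not claim that the period is $1$, as it is in \cite[Conj.\,5.2]{Wa}.
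\end{remark}

\section{$(\phi,\nabla)$-modules $M_i$}\label{S2}

Until Sect.\,\ref{S4.3}, $G$ is the full image of inertia in $\operatorname{Aut}V(M)$.

\subsection{Two slope filtrations}\label{S2.1}
We work with $(\phi,\nabla)$-modules $T$ over $\Ed$ for the $q$-Frobenius $\sigma$, so that $\nabla\phi=q\phi\nabla$. Let $\mathbf 1(\mu)$ be $\Ed$ with $\phi=p^\mu\sigma$ and $\nabla=\partial$. Let $\mathcal C$ be the Tannakian category generated by $M$ and $\mathbf 1(1)$. The formula of Sect.\,\ref{S1.3} defines a fibre functor $V$ on $\mathcal C$ over $E$. We use the same formula for $\phi$-modules over other subfields of $\Et$. The $\mu$ with $V^\mu(T)\neq0$ are the \emph{degrees} of $T$, and $T$ is \emph{pure} if it has only one degree. The word \emph{span} means $\Et$-span. We need the following known facts for $T\in\mathcal C$.
\medskip

(F1) The span of $V^{\leqslant\mu}(T)$ comes from a $(\phi,\nabla)$-submodule $T_\E^{\leqslant\mu}$ of $T_\E$. A pure $\phi$-module $T'$ over $\Es$ contains $V(T')$, cf.\,\cite{Ka, Fo}.

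(F2) The span of $V^{\geqslant\mu}(T)$ is defined over $\Etd$. A pure $\phi$-module $T'$ over $\Etd$ contains $V(T')$, cf.\,\cite[Prop.\,5.5]{dJ}, \cite[Prop.\,5.11]{Ke2}.

(F3) The multiplication map $\Etd\otimes_{\Ed}\E\to\Et$ is injective, cf.\,\cite[Prop.\,8.1]{dJ}, \cite[Sect.\,4]{Ke3}.

(F4) If $T$ is pure of degree $0$, then inertia acts on $V(T)$ through a finite group, \cite{Ts1}.
\medskip

In a pure $(\phi,\nabla)$-module over $\Es$ of degree $\mu$, the operator $\nabla$ kills $V^\mu$, because it maps $V^\mu$ to $V^{\mu-h}=0$.

Let $\mathbf G$ be the Tannakian group of $(\mathcal C,V)$. Let $\GG\subset\End_EV(M)$ be the Lie algebra of the kernel of the action of $\mathbf G$ on $V(\mathbf 1(1))$. The grading of $V$ is a cocharacter of $\mathbf G$. Hence $\GG=\bigoplus_m\GG^m$, where $\GG^m$ raises degrees by $m$, and $\operatorname{Lie}\mathbf G$ is spanned by $\GG$ and the degree operator. The group $\Gamma_K$ maps to $\mathbf G(E)$, and $\g\subset\GG^0$.

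\begin{Lem}\label{L2.1}
A graded subspace of $V(T)$ which is stable under $\GG$ and $\Gamma_K$ comes from a subobject of $T$.
\end{Lem}

\begin{proof}
It is enough to show that $\Gamma_K$ maps onto the group of components of $\mathbf G$. Let $T_0\in\mathcal C$ correspond to the regular representation of that finite group. It is pure of degree $0$. A $\Gamma_K$-invariant $x\in V(T_0)$ lies in $(T_0)_\E$ by (F1) and in $(T_0)_{\Etd}$ by (F2). So $x\in T_0$ by (F3). Since $\phi x=x$ and $\nabla x=0$, it is $\mathbf G$-invariant. Thus $\Gamma_K$ fixes only the constant functions on the group of components.
\end{proof}

The next lemma is proved by de Jong's method. Part b) is the $\dagger$-hull argument of \cite{Ts2, DA}.

\begin{Lem}\label{L2.2}
Let $U\subset V(T)$ be a graded subspace.

{\rm a)} If the span of $U$ is defined over $\Etd$, then $U$ is stable under $\GG^m$ for all $m>0$.

{\rm b)} If the span of $U$ comes from a $\nabla$-stable subspace of $T_{\Es}$, then $U$ is stable under $\GG^m$ for all $m<0$. If, in addition, $U$ is a line of degree $\mu$, then $U\subset V(T')$ for a subobject $T'\subset T$ with all degrees $\geqslant\mu$.
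\end{Lem}

\begin{proof}
Passing to an exterior power, we can assume that $U=Ex$ with $x\in V^\mu(T)$.

a) By (F2), $x\in T_{\Etd}$. The kernel $T'$ of $T\to T_\E/T_\E^{\leqslant\mu}$ is a subobject with all degrees $\leqslant\mu$. By (F3), $(T/T')_{\Etd}$ embeds into $(T_\E/T_\E^{\leqslant\mu})\otimes_\E\Et$, where $x$ vanishes. So $x\in V(T')$, and $\GG^mx=0$ for $m>0$.

b) By (F1), $x\in T_{\Es}$ and $\nabla x=0$. The span of the $\Gamma_K$-conjugates of $x$ descends to a $(\phi,\nabla)$-submodule $T_1\subset T_\E$, pure of degree $\mu$. Let $T'\subset T$ be the annihilator of the kernel of $T^\vee\to T_1^\vee$. Then $T'$ is a subobject and $x\in V(T')$. By (F3), $(T'^\vee)_{\Etd}$ embeds into $(T_1^\vee)_{\Et}$. By (F2), the source contains the part of $V(T'^\vee)$ of highest degree, so this degree is $-\mu$. Hence all degrees of $T'$ are $\geqslant\mu$, and $\GG^mx=0$ for $m<0$.
\end{proof}

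\subsection{Construction of the modules $M_i$}\label{S2.2}
Introduce the ideals
$$\lf_i=\sum_{1\leqslant m\leqslant i}[\GG^{-m},\GG^m]\subset\GG^0,\qquad \lf_0=0.$$
Let $\phi_0$ act on $\mathbf 1(1)$ as $\sigma_0$. It permutes the subobjects of each tensor construction on $M\oplus\mathbf 1(1)$, and $\mathbf G$ is the stabilizer of all these subobjects. So conjugation by $\phi_0$ preserves every $\GG^m$. On $\GG^0$ it gives a semilinear action of $\operatorname{Gal}(E/\Q_p)$, which preserves $\lf_i$ and fixes the elements of $\g$. By Galois descent,
\begin{equation}\label{E2.1}
\g_E\subset\GG^0,\qquad \g_E\cap\lf_i=(\g\cap\lf_i)_E.
\end{equation}

\begin{definition}
An object of $\mathcal C$ \emph{has gap} $i\geqslant1$ if each of its degrees is either $0$ or at least $i$.
\end{definition}

\begin{Prop}\label{P2.3}
For each $i\geqslant1$ there is $M_i\in\mathcal C$ with gap $i$ such that the annihilator of $H_i:=V^0(M_i)$ in $\GG^0$ is $\lf_{i-1}$.
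\end{Prop}

\begin{proof}
Let $\mathfrak n$ be the subalgebra generated by $\GG^1,\dots,\GG^{i-1}$, and put $\qf=\GG^{<0}\oplus\lf_{i-1}\oplus\mathfrak n$. The first two summands form a subalgebra, and $[\GG^m,\qf]\subset\qf$ for $0<m<i$. So $\qf$ is a graded subalgebra. It is normalized by $\GG^0$ and by $\Gamma_K$.

Since $\qf$ is generated by nilpotent endomorphisms, it is the Lie algebra of an algebraic subgroup of $\GL(V(M))$ generated by unipotent subgroups, \cite[7.6]{Bo}. This subgroup has no non-trivial characters. By Chevalley's theorem \cite[5.1]{Bo} it is therefore the stabilizer of a vector in $V(T)$, for some tensor construction $T$ on $M$. Let $U=\bigoplus_\mu U^\mu\subset V(T)$ be the subspace killed by $\qf$. Its annihilator in $\GG^0$ is $\qf\cap\GG^0=\lf_{i-1}$.

The space $U^\mu$ is stable under $\GG^{\leqslant0}$ and $\Gamma_K$, and is killed by $\GG^1,\dots,\GG^{i-1}$. So the $\GG$-module generated by $U^\mu$ is the sum of $U^\mu$ and of a part in degrees $\geqslant\mu+i$. By Lemma \ref{L2.1} it equals $V(T_\mu)$ for some $T_\mu\subset T$. Take $M_i=\bigoplus_\mu T_\mu\otimes\mathbf 1(-\mu)$.
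\end{proof}

\subsection{The connection and the series $\kappa$}\label{S2.3}
By Hensel's lemma, the substitution $t\mapsto t(1+Z)$ extends to the Taylor map
$$\tau:\OO^{sep}\longrightarrow\OO^{sep}[[Z]],\qquad \tau(x)\equiv x\bmod Z.$$
On $\Et[[Z]]$ put $\sigma(Z)=(1+Z)^q-1$ and $\partial=(1+Z)\,d/dZ$. Then $\tau$ commutes with $\sigma$ and $\partial$. The coefficient of $Z^j$ in a series $X$ is denoted by $X_j$.

For the rest of Sect.\,\ref{S2} fix $T\in\mathcal C$ with gap $i$. Put $H=V^0(T)$, $r=\dim H$ and $H'=V^i(T)$; the space $H'$ may be zero. After a choice of basis, the elements of $T$ are columns, $\phi=\mathbf A\sigma$ and $\nabla=\partial+\mathbf B$. Let $f$ and $w$ be matrices whose columns are bases of $H$ and $H'$. They identify $\Hom(H',H)$, $\Hom(H,H')$ and $\End H$ with spaces of matrices. Linear forms on these spaces will be extended to larger rings of scalars by linearity. Let $\pr$ denote the first $r$ rows of a matrix.

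We arrange that
$$\Phi:=\pr f\in\GL_r(\OO^{sep}).$$
To do so, take for $f$ a basis of a $\Gamma_K$-stable lattice. By (F1) and Hilbert's Theorem 90, the $\OO^{sep}$-module generated by $f$ has a basis $f_0$ in $T_\E$. As $\Ed$ is dense in $\E$, we can choose the basis of $T$ so that $\pr f_0\equiv1\bmod p$. Then
$$g\Phi=\Phi\rho(g)\ \ (g\in\Gamma_K),\qquad A:=\Phi\,\sigma(\Phi)^{-1}\in\GL_r(\OO),$$
where $\rho:\Gamma_K\to\GL_r(W(k))$ gives the action on $H$.

Let $P$ be the matrix over $\Ed[[Z]]$ with $P_0=1$ and $(\partial+\tau\mathbf B)P=0$. Since $\nabla f=0$, we have $\tau f=Pf$. Define
$$\kappa=\tau(\Phi)^{-1}\pr(Pw)\in\Hom(H',H)\otimes_E\Et[[Z]].$$

Put $w'=w-f\kappa_0$. Its columns lie in the span of $T_\E^{\leqslant i}\cap\Ker(\pr)$, and this space maps isomorphically onto the pure module $T_\E^{\leqslant i}/T_\E^{\leqslant0}$. By (F1), $w'$ has entries in $\Es$, and there are matrices $\omega$, $\alpha$ over $\Es$ with
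$$\nabla w'=-f\omega,\qquad \phi w'=p^iw'-f\alpha.$$
We claim that
\begin{equation}\label{E2.2}
\partial\kappa=\tau\omega,\qquad(\sigma-p^i)\kappa=\tau\alpha.
\end{equation}
Indeed, let $\kappa'$ satisfy $\partial\kappa'=\tau\omega$ and $\kappa'_0=\kappa_0$. Then $\tau w'+\tau(f)\kappa'$ is killed by $\partial+\tau\mathbf B$ and has constant term $w$. So it equals $Pw$, and applying $\pr$ gives $\kappa'=\kappa$. Similarly, $\tau(\mathbf A)\sigma(Pw)$ is a solution with constant term $p^iw$, so it equals $p^iPw$. This gives the second relation. The first relation implies $|\kappa_j|=O(j)$.

The following is a variant of the splitting theorem for bounded modules of Chiarellotto--Tsuzuki \cite{CT}.

\begin{Prop}\label{P2.4}
Let $\xi$ be a linear form on $\Hom(H',H)$ such that $|\xi(\kappa_j)|=o(j^{i/h})$. Then $\xi(\kappa)\in\tau(\Es)$, and $\xi$ vanishes on the image of $\GG^{-i}$.
\end{Prop}

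\begin{proof}
Consider any series $X\in\Et[[Z]]$ with $|X_j|=o(j^{i/h})$ and $(\sigma-p^i)X=\tau b$, where $b\in\OO^{sep}$. Put $|X|_\varrho=\sup_j|X_j|\varrho^j$. For $\varrho<1$ close to $1$ we have $|\sigma X|_\varrho=|X|_{\varrho^q}$. If $|X|_\varrho>1$ for such a $\varrho$, the equation gives $|X|_{\varrho^{1/q^m}}=p^{im}|X|_\varrho$ for all $m\geqslant0$. But the growth condition gives $|X|_{\varrho^{1/q^m}}=o(p^{im})$. So $X$ is integral.

Modulo $p$ the equation reads $\bar X^q=\tau\bar b$. An element of $K^{sep}$ whose Taylor series has no linear term is a $p$-th power. Using this $h$ times, we get $X\equiv\tau a\bmod p$ for some $a\in\OO^{sep}$. The series $(X-\tau a)/p$ satisfies the same assumptions as $X$. Iterating, we obtain $X\in\tau(\OO^{sep})$.

By \eqref{E2.2} this applies to a multiple of $\xi(\kappa)$. So $\xi(\kappa)=\tau a$, where $a=\xi(\kappa_0)\in\Es$ and $\partial a=\xi(\omega)$.

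Suppose $\xi\ne0$ and choose $x_0$ with $\xi(x_0)=1$. Regard $w$ as one vector of $V(T^{\oplus\dim H'})$, and put $U=Ew\oplus f\cdot\Ker\xi$. The span of $U$ is generated by $f\cdot\Ker\xi$ and $w'+afx_0$. We have $\nabla(w'+afx_0)=f(\xi(\omega)x_0-\omega)$, which lies in the span of $f\cdot\Ker\xi$. By Lemma \ref{L2.2}\,b), $\GG^{-i}w\subset f\cdot\Ker\xi$.
\end{proof}

The next statement reflects the splitting of slope filtrations at gaps larger than $1$, cf.\,\cite{DK}.

\begin{Cor}\label{C2.5}
$\g\subset\lf_h$.
\end{Cor}

\begin{proof}
Let $T$ be the quotient of $M_{h+1}$ by its largest subobject with only positive degrees. Then $V^0(T)=H_{h+1}$, and $T$ has no non-zero subobject with only positive degrees. Suppose $T$ has a positive degree, and let $i>h$ be the least one. Since $|\kappa_j|=O(j)$, Prop.\,\ref{P2.4} applies to every $\xi$. So $\kappa_0$ has entries in $\Es$ and $\partial\kappa_0=\omega$. Then $w=w'+f\kappa_0$ is a horizontal matrix over $\Es$, and Lemma \ref{L2.2}\,b) gives a contradiction. Thus $T$ is pure, and $\g$ kills $H_{h+1}$ by (F4).
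\end{proof}

\subsection{The matrix $\nu$}\label{S2.4}
We now isolate the main term in the high $p$-adic digits of $f$.

\begin{Prop}\label{P2.6}
There is $\nu\in\Hom(H,H')\otimes_E\Et$ with the following properties.

{\rm a)} The matrix $(1-p^i\sigma)\nu$ has entries in $\Etd$.

{\rm b)} If $\zeta$ is a linear form on $\Hom(H,H')$ and $\zeta(\nu)\in\Etd$, then $\zeta(\nu)=0$ and $\zeta$ vanishes on the image of $\GG^i$.

{\rm c)} For any matrix $\mathbf R$ over $\Ed$ there is $C$ such that, for each integer $c\geqslant0$ and all sufficiently large $n$,
$$\|p^{-in}\mathbf Rf-p^{-ic}\mathbf Rw\,\sigma^{n-c}\nu\|\leqslant C(c+1)q^{n-c}.$$
\end{Prop}

\begin{proof}
Apply (F2) to the quotient of $T_{\Etd}$ by its part of degrees $\geqslant i$. We get
$$f=f^\dagger+w\nu+f'',$$
where $f^\dagger$ has entries in $\Etd$ and the columns of $f''$ lie in the span of $V^{>i}(T)$. By (F2) again, $w$ is congruent modulo this span to a matrix over $\Etd$. So $\nu$ can be changed by any matrix over $\Etd$. We choose its entries in a fixed $E$-linear complement of $\Etd$ in $\Et$.

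The matrix $\beta=\phi f^\dagger-f^\dagger=(1-\phi)(w\nu+f'')$ has entries in $\Etd$. Reducing modulo the span of $V^{>i}(T)$ gives a).

In b), $\zeta(\nu)=0$ by our choice of $\nu$. Therefore the span of
$$Ef\oplus w\cdot\Ker\zeta\oplus V^{>i}(T^{\oplus r})\subset V(T^{\oplus r})$$
does not change when $f$ is replaced by $f^\dagger$. So it is defined over $\Etd$, and Lemma \ref{L2.2}\,a) gives $\GG^if\subset w\cdot\Ker\zeta$.

For c), apply $\phi^{n-c}$ to the decomposition of $f$:
$$f=f^\dagger+\sum_{0\leqslant l<n-c}\phi^l\beta+p^{i(n-c)}w\,\sigma^{n-c}\nu+\phi^{n-c}f''.$$
Here $\|p^{-in}\mathbf Rf^\dagger\|=O(n)$, and $p^{-in}\mathbf R\phi^{n-c}f''$ is integral for large $n$. By (F2), the span of $V^{\geqslant i}(T)$ has a basis $\mathbf e$ over $\Etd$ in which the matrix of $\phi$ is triangular with diagonal entries $p^\mu$, $\mu\geqslant i$. After rescaling $\mathbf e$ by powers of $p$, this matrix is $p^iB$ with $B$ integral. Write $\beta=\mathbf e\,b$. Then
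$$p^{-il}\mathbf R\phi^l\beta=\mathbf R\mathbf e\cdot B\,\sigma(B)\cdots\sigma^{l-1}(B)\,\sigma^l(b).$$
By \eqref{E1.1}, $\|p^{-il}\mathbf R\phi^l\beta\|_m\leqslant C'(m+1)q^l$ for all $l,m\geqslant0$. Take $m=i(n-l)$, and note that $(n-l+1)q^l\leqslant(c+1)q^{n-c}$ for $l\leqslant n-c$.
\end{proof}

\begin{Lem}\label{L2.7}
If $i\leqslant h$, there is $C$ such that for all $j,m\geqslant0$,
\begin{equation}\label{E2.3}
\|\tau(A^{\pm1})_j\|_m\leqslant Cq^{m/i},\qquad\|\tau(\Phi^{\pm1})_j\|_m\leqslant C(j+1)q^{m/i}.
\end{equation}
\end{Lem}

\begin{proof}
The elements $x\in W(\bar K)$ with $\|x\|_m=O(q^{m/i})$ form a $\sigma$-stable ring. If such an $x$ is a unit of $W(\bar K)$, then $x^{-1}$ lies in this ring. Indeed, write $x=[x_0](1-\sum_{l\geqslant1}p^l[y_l])$ with $-\ord y_l\leqslant C'(q^{l/i}-1)$, expand the geometric series, and use that $q^{l/i}-1$ is superadditive in $l$.

By Prop.\,\ref{P2.6}\,c) with $c=0$, this ring contains the entries of $\Phi$. So it contains those of $\Phi^{-1}$ and $A^{\pm1}$. On $\OO$ the substitution $t\mapsto t(1+Z)$ does not increase orders of poles. This gives the first bound.

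Put $A_{(l)}=A\,\sigma(A)\cdots\sigma^{l-1}(A)$, so that $\Phi=A_{(l)}\sigma^l\Phi$. Then $\tau\Phi-\tau(A_{(l)})\sigma^l\Phi$ is an integral multiple of $\sigma^l(Z)$, so each of its coefficients tends to $0$ as $l\to\infty$. Therefore, cf.\,\cite[Prop.\,2.4]{Ab} for the terms linear in $Z$,
\begin{equation}\label{E2.4}
\tau\Phi=\Phi+\sum_{l\geqslant0}\tau(A_{(l)})\,\sigma^l(\tau A-A)\,\sigma^{l+1}(\Phi).
\end{equation}
The $l$-th summand is $\sigma^l(Z)Q$, where $Q$ is integral and all its coefficients satisfy $\|\cdot\|_m\leqslant C''q^{l+m/i}$. For $1\leqslant j'\leqslant\min(j,q^l)$, the coefficient $\binom{q^l}{j'}$ of $\sigma^l(Z)$ is divisible by some $p^a\geqslant q^l/j$. Since $i\leqslant h$, the contribution of this summand to $\|\tau(\Phi)_j\|_m$ is at most
$$C''q^{l+(m-a)/i}\leqslant C''p^{-a}q^{l+m/i}\leqslant C''jq^{m/i}.$$
The same argument applies to the transpose of $\Phi^{-1}$.
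\end{proof}

\section{Ramification filtration and Taylor series}\label{S3}

\subsection{Monodromy on a disc}\label{S3.1}
Modulo $p$ we write $z$ in place of $Z$, so that $\tau:K^{sep}\to\CC[[z]]$. For rational $v>0$, let $R_v\subset\CC[[z]]$ be the ring of series which converge on the disc $\ord z\geqslant v$. The next lemma is standard, cf.\,\cite{De, AS}.

\begin{Lem}\label{L3.1}
Let $L/K$ be a finite Galois extension. There is a ring $R\subset\CC[[z]]$ with an action of $\Gamma_K^{(v)}$, such that $R_v$ is its ring of invariants and $\tau$ maps $L$ equivariantly into $R$.
\end{Lem}

\begin{proof}
Write $L=k'((\pi))$. Let $I$ be the inertia group of $L/K$, $e$ its order, and $\psi$ the Herbrand function. A series $x=x(\pi)\in L$ defines a function $\hat x=x(u)$ on the punctured open unit disc over $\CC$. The group $I$ acts on functions by the isometric substitutions $u\mapsto\widehat{g\pi}$, and $x\mapsto\hat x$ is equivariant. The function $z=\hat t/t-1$ is invariant. By Weierstrass preparation, $tz$ equals $\prod_{g\in I}(u-g\pi)$ up to a unit of $O_\CC[[u]]$.

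Let $R$ be the ring of functions on the disc $\ord(u-\pi)\geqslant(1+\psi(v))/e$. This disc contains $g\pi$ iff $g\in I^{(v)}$, so it is stable under $I^{(v)}$. By \cite[IV, Sect.\,3, Lemma 3]{Se}, the Gauss valuation of $z$ on it is
$$\frac1e\sum_{g\in I}\min\big(1+\psi(v),\,e\ord(g\pi-\pi)\big)-1=v.$$
So $R$ is finite of degree $|I^{(v)}|$ over the normal ring $R_v$. As $I^{(v)}$ acts faithfully, its ring of invariants is $R_v$. Finally, $z$ is a local parameter at $u=\pi$. Expansion in $z$ embeds $R$ into $\CC[[z]]$ and takes $\hat x$ to $\tau x$.
\end{proof}

\subsection{Passage to Witt vectors}\label{S3.2}
Put $y=[z]$. Then
$$W_e(\CC[[z]]^{perf})=\bigcup_lW_e(\CC)[[y^{1/p^l}]],$$
because the right side is flat over $\Z/p^e$ and has the required reduction. In this ring,
\begin{equation}\label{E3.1}
\sum_jx_jy^j\in W_e(R_v^{perf})\iff vj-\|x_j\|_e\to+\infty.
\end{equation}
Indeed, the series satisfying the condition on the right form a ring with image $R_v^{perf}$ modulo $p$. It contains the Teichm\"uller lifts of the elements of $R_v^{perf}$, which are $p^e$-th powers of arbitrary lifts of their $p^e$-th roots. Now use induction on $e$.

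Map $W_e(\CC)[[Z]]$ to $W_e(\CC[[z]]^{perf})$ by $1+Z\mapsto[1+z]$. This commutes with $\sigma$. Under this map, $\tau$ on $\OO^{sep}/p^e$ becomes the restriction of the map of Witt vectors induced by $\tau:\bar K\to\CC[[z]]^{perf}$. To see this, note that both maps commute with $\sigma$ and agree modulo $p$. If they agree modulo $p^l$, their difference modulo $p^{l+1}$ is a derivation $d$ of $K^{sep}$ with $d(x)^q=d(x^q)=0$, so it vanishes.

Thus a series $X=\sum X_jZ^j$ with coefficients in $p^{-e}W(\CC)/W(\CC)$ has a second expansion $X=\sum\wt X_jy^j$, where $j\in p^{-e}\Z_{\geqslant0}$. We put $\wt X_j=0$ for all other rational $j$.

\begin{Lem}\label{L3.2}
{\rm a)} $\wt X_j$ is a linear combination of the $X_{j'}$ with $j\leqslant j'\leqslant j+e$. Its coefficients are integers which do not depend on $X$.

{\rm b)} If $a,b\geqslant0$ and $\|\wt X_j\|\leqslant aj+b$ for all $j$, then $\|X_j\|\leqslant aj+b+ae^2$ for all $j$.
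\end{Lem}

\begin{proof}
Modulo $p^e$ we have $Z=(1+y^{1/p^e})^{p^e}-1=y+pQ$, where $Q$ has integer coefficients and exponents in $(0,1)$. The binomial formula gives a).

For b), let $x_j$ be the common reduction of $p^eX_j$ and $p^e\wt X_j$ modulo $p$. By a), the series $X-p^{-e}\sum[x_j]Z^j$ satisfies the assumption with $e-1$ and $b+ae$ in place of $e$ and $b$. Use induction on $e$.
\end{proof}

\subsection{Frobenius sequences}\label{S3.3}

\begin{definition}
A sequence is \emph{quasi-affine} if for $n\gg0$ it equals $a(n)q^n+b(n)$, where $a$ and $b$ are periodic with rational values.
\end{definition}

The order relation between two quasi-affine sequences is eventually periodic in $n$. So the maximum of finitely many of them is quasi-affine.

\begin{Lem}\label{L3.3}
Let $g_a,x_a\in\Et$ be finite families, and put $s_n=\|\sum_ag_a\sigma^nx_a\|$.

{\rm a)} The sequence $s_n$ is quasi-affine.

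{\rm b)} There are $c_a\in E$ such that $\max_a|c_a|=\max_a|g_a|$ and
$$\Big\|\sum_ac_ax_a\Big\|\leqslant\limsup_n q^{-n}s_n.$$
\end{Lem}

\begin{proof}
We can change $g_a$ and $x_a$ modulo a high power of $p$. So we can assume that they lie in $W(k')(([\pi]))[1/p]$, with $k'$ and $\pi$ as in Sect.\,\ref{S1.2}. Write $g_a=\sum_\alpha g_{a\alpha}[\pi]^\alpha$ and $x_a=\sum_\beta x_{a\beta}[\pi]^\beta$. Then
$$\sum_ag_a\sigma^nx_a=\sum_{\beta,\alpha}c_{\beta\alpha}(n)[\pi]^{\beta q^n+\alpha},\qquad c_{\beta\alpha}(n)=\sum_ag_{a\alpha}\sigma^n(x_{a\beta}).$$
The indices $\alpha,\beta$ are bounded below, and $c_{\beta\alpha}(n)$ depends only on $n$ modulo $[k':k]$. Fix this residue class. Let $(\beta,\alpha)$ be the lexicographically first pair with non-integral $c_{\beta\alpha}(n)$. Then $s_n=\max(0,-(\beta q^n+\alpha)\ord\pi)$ for large $n$ in the class. If there is no such pair, $s_n=0$. This proves a).

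It also shows that if $-\beta\ord\pi>\limsup q^{-n}s_n$, then $c_{\beta\alpha}(n)$ is integral for all $\alpha$ and $n$. Choose $\alpha$ and $\gamma\in W(k')$ such that the traces $c_a\in E$ of $\gamma g_{a\alpha}$ satisfy $\max|c_a|=\max|g_a|$. For every $\beta$ as above,
$$\sum_ac_ax_{a\beta}=\sum_{n\bmod[k':k]}\sigma^{-n}\big(\gamma\,c_{\beta\alpha}(n)\big)$$
is integral. This proves b).
\end{proof}

\subsection{The breaks of a linear form}\label{S3.4}
For $1\leqslant i\leqslant h$ apply Sect.\,\ref{S2.3} and \ref{S2.4} to $T=M_i$. We write $\rho_i$ for the action on $H_i$. We omit the index $i$ from $\Phi$, $A$, $\kappa$, $\nu$ and the other matrices attached to $M_i$. Fix $E$-linear forms $\lambda_i$ on $\End H_i$ and put
$$\chi_n(g)=\sum_{i=1}^hp^{-in}\lambda_i(\rho_i(g)-1)\in E/W(k).$$

\begin{Prop}\label{P3.4}
Let $\delta>0$ be rational.

{\rm a)} There is $c$ such that $\rho_i(g)\equiv1\bmod p^{i(n-c)}$ for $n\gg0$ and $g\in\Gamma_K^{(\delta q^n)}$.

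{\rm b)} There is a quasi-affine sequence $b_n$ such that, for $n\gg0$ and $v\geqslant\delta q^n$, the function $\chi_n$ vanishes on $\Gamma_K^{(v)}$ iff $v>b_n$.

{\rm c)} Suppose that only one form $\lambda_i$ is non-zero, that it has integral coefficients, and that $\chi_n$ vanishes on $\Gamma_K^{(\delta q^n)}$ for all $n\gg0$. Then there is $B$ such that, for each $j$ and all sufficiently large $c'$,
$$\limsup_nq^{-n}\|p^{-ic'}\lambda_i(\kappa_j\,\sigma^{n-c'}\nu)\|\leqslant\delta j+B.$$
\end{Prop}

\begin{proof}
Replacing each $\lambda_i$ by $p^{il}\lambda_i$ only shifts $n$ by $l$. As $\delta$ is arbitrary, we can assume that all $\lambda_i$ have integral coefficients.

Take $C$ such that \eqref{E2.3} holds for all $M_i$. Choose $c\geqslant1$ such that $\varepsilon:=Cq^{-c}\leqslant\delta/4q$, and put $e=hc$. Let $n\geqslant2c$. Define $S$ and $S'$ by deleting from all coefficients of $\tau\Phi$ and $\tau\Phi^{-1}$ the Teichm\"uller digits of index $\geqslant i(n-c)$. By \eqref{E2.3},
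\begin{equation}\label{E3.2}
\|S_j\|_m,\ \|S'_j\|_m\leqslant\varepsilon(j+1)q^n\quad\text{for all }j,m.
\end{equation}
The matrix $Y=S'\tau(\Phi)$ is congruent to $1$ modulo $p^{i(n-c)}$. So
$$X=\sum_ip^{-in}\lambda_i(Y-1)$$
can be viewed as a series with coefficients in $p^{-e}W(\CC)/W(\CC)$.
\medskip

\emph{Step 1: the monodromy of $X$.} Let $v\geqslant\delta q^n$ be rational. Apply Lemma \ref{L3.1} to a field $L$ which trivializes all $\rho_i$ modulo $p^{hn}$. By \eqref{E3.1}, \eqref{E3.2} and Lemma \ref{L3.2}\,a), the entries of $S'$ give elements of $W_{hn}(R_v^{perf})$. So $Y$ gives a matrix over $W_{hn}(R^{perf})$, and $gY=Y\rho_i(g)$ for $g\in\Gamma_K^{(v)}$.

Since $Y\equiv1\bmod p^{i(n-c)}$, this proves a). It then gives $gY-Y\equiv\rho_i(g)-1\bmod p^{in}$, that is, $gX-X=\chi_n(g)$. By \eqref{E3.1},
\begin{equation}\label{E3.3}
\chi_n(\Gamma_K^{(v)})=0\iff vj-\|\wt X_j\|\to+\infty.
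\end{equation}

\emph{Step 2: reduction to finitely many coefficients.} We have
$$\sigma Y-Y=\big(\sigma(S')\tau(A^{-1})-S'\big)\,\tau(\Phi).$$
The bracket is divisible by $p^{i(n-c)}$. By \eqref{E2.3} and \eqref{E3.2}, its $j$-th coefficient satisfies $\|\cdot\|_{in}\leqslant(C+q\varepsilon(j+1))q^n$. By \eqref{E1.1}, multiplication by $\tau(\Phi)$ adds at most $C(j+1)q^c$ to this bound. So for large $n$, the series $\Delta=\sigma X-X$ satisfies $\|\Delta_j\|\leqslant(C+\frac\delta2(j+1))q^n$ for all $j$.

Choose $J\geqslant1$, independent of $n$, such that
$$C+\tfrac\delta2(j+e+1)\leqslant\tfrac34\delta j\quad\text{for }j\geqslant J.$$
By Lemma \ref{L3.2}\,a), $\|\wt\Delta_j\|\leqslant\frac34\delta q^nj$ for $j\geqslant J$. Put
$$b_n=\max\Big(\tfrac34\delta q^n,\ \max_{J\leqslant j<qJ}\|\wt X_j\|/j\Big).$$
The relation $\wt X_{qj}=\sigma\wt X_j-\wt\Delta_{qj}$ shows that $\|\wt X_j\|\leqslant b_nj$ for all $j\geqslant J$. If $b_n>\frac34\delta q^n$, equality holds for some $j\geqslant J$, and then for all $q^lj$ with $l\geqslant0$. So the conditions in \eqref{E3.3} hold iff $v>b_n$. This extends to irrational $v$, because $b_n$ is rational and $\chi_n$ factors through a finite quotient of $\Gamma_K$, whose breaks are rational.
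\medskip

\emph{Step 3: the main term.} Fix $j$. We claim that for all sufficiently large $c'$, and then for all sufficiently large $n$,
\begin{equation}\label{E3.4}
\Big\|X_j-\sum_ip^{-ic'}\lambda_i(\kappa_j\,\sigma^{n-c'}\nu)\Big\|\leqslant\tfrac\delta2(j+1)q^n.
\end{equation}
Indeed,
$$Y-1\equiv\tau(\Phi^{-1})(\tau\Phi-S)+(S'S-1)\mod p^{in},$$
and $\|(S'S-1)_j\|_{in}\leqslant\varepsilon(j+2)q^n$. Recall that $\tau(\Phi)_l=\pr(P_l)f$. By Prop.\,\ref{P2.6}\,c) and \eqref{E3.2}, for $l\leqslant j$ the matrix
$$p^{-in}(\tau\Phi-S)_l-p^{-ic'}\pr(P_l)\,w\,\sigma^{n-c'}\nu$$
has size at most $\varepsilon(j+1)q^n$. Its denominators are bounded independently of $n$. By \eqref{E1.1}, multiplication by the fixed integral matrix $\tau(\Phi^{-1})_{j-l}$ adds only $O(1)$ to its size. Summing over $l$ and using the definition of $\kappa$, we get \eqref{E3.4}.

Choose one $c'$ which serves for all $j\leqslant qJ+e$. By Lemma \ref{L3.2}\,a), each $\wt X_j$ with $J\leqslant j<qJ$ differs from a sequence $\sum_ag_a\sigma^nx_a$ by a term of size at most $\frac34\delta q^nj$. Such terms do not affect $b_n$. So $b_n$ is quasi-affine by Lemma \ref{L3.3}\,a). This proves b).

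Under the assumptions of c), $b_n<\delta q^n$ for $n\gg0$. For the finitely many $j<J$, \eqref{E3.4} gives $\|\wt X_j\|=O(q^n)$. So there is $B'$ with $\|\wt X_j\|\leqslant(\delta j+B')q^n$ for all $j$ and all $n\gg0$. Now Lemma \ref{L3.2}\,b) and \eqref{E3.4} give c).
\end{proof}

\subsection{Non-vanishing of the main term}\label{S3.5}

\begin{Prop}\label{P3.5}
Let $1\leqslant i\leqslant h$, and let $\lambda$ be a linear form on $\End H_i$ such that
$$\sup\big\{|p^{-in}\lambda(\rho_i(g)-1)|\ :\ g\in\Gamma_K^{(q^n)}\big\}\longrightarrow0\quad(n\to\infty).$$
Then $\lambda$ vanishes on the image of $\lf_i$.
\end{Prop}

\begin{proof}
We can assume that $\lambda$ is integral. Then Prop.\,\ref{P3.4}\,c) applies with $\delta=q^{-l}$ for every $l\geqslant0$.

Write $\nu=\sum_ax_au_a$, where the $x_a$ form an $E$-basis of the space generated by the entries of $\nu$, and $u_a\in\Hom(H,H')$. By Prop.\,\ref{P2.6}\,b), no non-trivial $E$-linear combination of the $x_a$ lies in $\Etd$, and the image of $\GG^i$ lies in $\sum_aEu_a$. Define linear forms on $\Hom(H',H)$ by $\xi_a(u)=\lambda(uu_a)$. Then
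$$\lambda(\kappa_j\,\sigma^n\nu)=\sum_a\xi_a(\kappa_j)\,\sigma^nx_a.$$

Let $\Sigma$ be the compact set of all $x=\sum c_ax_a$ with $c_a\in E$ and $\max|c_a|=1$. We claim that there are $c_0>0$ and $n_0$ such that
\begin{equation}\label{E3.5}
\|x\|_{in}\geqslant c_0q^n\quad\text{for all }x\in\Sigma,\ n\geqslant n_0.
\end{equation}
By Prop.\,\ref{P2.6}\,a), there is $C>0$ with $\|(1-p^i\sigma)x\|_{in}\leqslant Cn$ for all $x\in\Sigma$ and $n\geqslant1$. We have
$$p^{-i(n+1)}x=\sigma(p^{-in}x)+p^{-i(n+1)}(1-p^i\sigma)x.$$
So the inequality $\|x\|_{in}>Cn$ implies $\|x\|_{i(n+1)}=q\|x\|_{in}>C(n+1)$. This inequality holds for some $n\geqslant1$, because $x\notin\Etd$. It is an open condition on $x$, so \eqref{E3.5} follows by compactness.

Fix $j$ such that some $\xi_a(\kappa_j)\ne0$, and write $\max_a|\xi_a(\kappa_j)|=p^m$. Apply Lemma \ref{L3.3}\,b) to $g_a=p^{-ic'}\xi_a(\kappa_j)$, with $c'$ large. By Prop.\,\ref{P3.4}\,c) and \eqref{E3.5}, we get $x\in\Sigma$ with
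$$c_0q^{c'-1+m/i}\leqslant\|x\|_{ic'+m}\leqslant q^{c'}(\delta j+B).$$
Here $B$ depends on $\delta$ but not on $j$, and $c_0$ depends on neither. As $\delta$ is arbitrarily small, $q^{m/i}=o(j)$. This means that $|\xi_a(\kappa_j)|=o(j^{i/h})$.

By Prop.\,\ref{P2.4}, all $\xi_a$ vanish on the image of $\GG^{-i}$. For $u\in\GG^{-i}$ and $u'\in\GG^i$, the bracket $[u,u']$ acts on $H_i$ as $uu'$, so it is killed by $\lambda$. Finally, $\lf_{i-1}$ acts on $H_i$ as zero.
\end{proof}

\section{Proof of Theorem \ref{T1.1}}\label{S4}

\subsection{Rescaling}\label{S4.1}
Choose subspaces $\g_i$ such that $\g\cap\lf_i=\g_1\oplus\dots\oplus\g_i$ for $1\leqslant i\leqslant h$. By Cor.\,\ref{C2.5} their sum is $\g$. If $\g_i\ne0$ then $\GG^i\ne0$, so $i/h$ is a difference of slopes. Let $\theta$ be as in the theorem.

The subspaces $\g\cap\lf_i$ are ideals. So for any lattice $\Lambda\subset\g$ there is $c$ with $[\theta^n\Lambda,\theta^n\Lambda]\subset p^{n-c}\theta^n\Lambda$ for all $n\geqslant0$. The Campbell--Hausdorff formula now gives the following, cf.\,\cite[Ch.\,9]{DDMS}.
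\medskip

$(*)$ \emph{Let $\Lambda'\subset\Lambda$ be lattices and $n\gg0$. Then $\exp(\theta^n\Lambda)$ is an open pro-$p$ subgroup of $G$, the subgroup $\exp(\theta^n\Lambda')$ is normal in it, and $x\mapsto\exp(\theta^nx)$ identifies the quotient with the additive group $\Lambda/\Lambda'$.}
\medskip

The groups $G^{(v)}$ have trivial intersection, so they shrink to $1$. For large $n$ we can therefore put
$$L_n=\theta^{-n}\log G^{(q^n)}\subset\g.$$
Clearly $\theta^mL_{n+m}\subset L_n$ for $m\geqslant0$. The kernel of the differential $d\rho_i$ on $\g$ is $\g_1\oplus\dots\oplus\g_{i-1}$. By Prop.\,\ref{P3.4}\,a), the $\g_i$-component of $\log g$ is then $O(p^{in})$ for $g\in G^{(q^n)}$. So all $L_n$ lie in one bounded set.

Let $\mu$ be a $\Q_p$-linear form on $\g$, and let $\mu_i$ be its composition with the projection onto $\g_i$. By \eqref{E2.1}, $d\rho_i$ is injective on $(\g_i)_E$. So there are $E$-linear forms $\lambda_i$ with $\lambda_i\circ d\rho_i=\mu$ on $\g_i$. Uniformly for $x$ in a bounded set,
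\begin{equation}\label{E4.1}
p^{-in}\lambda_i\big(\rho_i(\exp\theta^nx)-1\big)=\mu_i(x)+O(p^n).
\end{equation}
By Prop.\,\ref{P3.4}\,b), there is a quasi-affine sequence $b_n(\mu)$ such that for $n\gg0$ and $v\geqslant q^n$,
\begin{equation}\label{E4.2}
\mu(\theta^{-n}\log G^{(v)})\subset\Z_p\iff v>b_n(\mu).
\end{equation}

\subsection{The lower bound}\label{S4.2}

\begin{Lem}\label{L4.1}
Some lattice of $\g$ is contained in $L_n$ for all $n\gg0$.
\end{Lem}

\begin{proof}
We first show that $\liminf_n\sup|\mu(L_n)|>0$ for every $\mu\ne0$. Let $i$ be the least index with $\mu_i\neq0$. As $\g_i\subset\lf_i$, Prop.\,\ref{P3.5} and \eqref{E4.1} show that $\sup|\mu_i(L_n)|$ does not tend to $0$. So there is $a$ such that $\mu_i(L_n)\not\subset p^a\Z_p$ for infinitely many $n$. By \eqref{E4.2} for $p^{-a}\mu_i$, this holds for all large $n$ in a residue class modulo some $N_1$.

The forms $p^{-im}\mu\theta^m$ tend to $\mu_i$ as $m\to\infty$. Choose $m_1$ such that for $m\geqslant m_1$ they agree with $\mu_i$ modulo $p^a$ on all the sets $L_n$. Given a large $n$, choose $m\in[m_1,m_1+N_1)$ with $n+m$ in our residue class. Then
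$$\mu(L_n)\supset\mu(\theta^mL_{n+m})\not\subset p^{a+i(m_1+N_1)}\Z_p,$$
as required.

Suppose the lemma is false, and fix a lattice $\Lambda$. Then there are $n_l\to\infty$ with $L_{n_l}\not\supset p^l\Lambda$. Passing to a subsequence, we can assume that the $L_{n_l}$ converge in the Hausdorff metric to a compact set $L_\infty$. By $(*)$ it is an additive subgroup. By the first part of the proof it spans $\g$, so it is a lattice.

For large $l$, the set $L_{n_l}$ lies in $L_\infty$ and maps onto $L_\infty/pL_\infty$. The group $\exp(p\,\theta^{n_l}L_\infty)$ consists of $p$-th powers, so it lies in the Frattini subgroup of $\exp(\theta^{n_l}L_\infty)$. Hence $L_{n_l}=L_\infty$ for all large $l$, a contradiction.
\end{proof}

In particular, all groups $G^{(v)}$ are open, and a bounded interval contains only finitely many breaks.

\subsection{End of the proof}\label{S4.3}
For $q^n\leqslant v\leqslant q^{n+1}$, the set $\theta^{-n}\log G^{(v)}$ lies between $\theta L_{n+1}$ and $L_n$. So for $n\gg0$ it lies between two fixed lattices. By $(*)$ it is itself a lattice, and it belongs to a fixed finite set $\mathcal S$.

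For $\Lambda\in\mathcal S$, let $b_n(\Lambda)$ be the maximum of the $b_n(\mu)$ over a basis of the dual lattice. By \eqref{E4.2}, for $q^n\leqslant v\leqslant q^{n+1}$,
\begin{center}
$\theta^{-n}\log G^{(v)}$ is the smallest $\Lambda\in\mathcal S$ such that $b_n(\Lambda)<v$.
\end{center}
The breaks in $[q^n,q^{n+1})$ are exactly the numbers $b_n(\Lambda)$ which lie in this interval.

Let $N$ be a common period of the coefficients of the quasi-affine sequences $b_n(\Lambda)$. For large $n$, the order relations between $q^n$, $q^{n+1}$ and all the $b_n(\Lambda)$ depend only on $n$ modulo $N$. So on each residue class, the interval $[q^n,q^{n+1})$ contains a fixed number of breaks. Each of them is a fixed affine function of $q^n$, and the corresponding lattice in $\mathcal S$ is fixed. Taking together the intervals with $Nm\leqslant n<N(m+1)$, we obtain the numbers $v_{m,j}$ and the lattices $\Lambda_j$.

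It remains to treat a quotient $G/G'$. We can choose the subspaces $\g_i$ so that $\operatorname{Lie}G'$ is the sum of its intersections with them. Then $\theta$ descends to the quotient. The upper numbering passes to quotients, so we take the images of the $\Lambda_j$. We discard each index $j$ for which $\Lambda_j$ and $\Lambda_{j+1}$ have the same image, where $\Lambda_{\ell+1}=\theta^N\Lambda_1$. This completes the proof of Theorem \ref{T1.1}.

\begin{remark}\label{R4.1}
If $\lambda$ kills $d\rho_i(\g_i)$, then it satisfies the assumption of Prop.\,\ref{P3.5}, by \eqref{E4.1}. Hence $\lf_i=\lf_{i-1}\oplus(\g_i)_E$. So for the full image of inertia we have $\g_E=\lf_h$, and the weight $i/h$ has multiplicity $\dim_E\lf_i/\lf_{i-1}$.
\end{remark}

\section{Global function fields}\label{S5}

We use the notation of Sect.\,\ref{S1.5}. The representation $\rho$ is ramified at finitely many places, cf.\,\cite[Sect.\,5]{Wa}. Let $K$ be the completion of $F$ at one of them. The rational crystalline cohomology of $\mathcal X_K$ over $\E$ comes from an overconvergent $F$-isocrystal $M$, cf.\,\cite{Ke1} and \cite[Sect.\,1.2]{KM2}. By crystalline base change and \cite[II.5]{Il},
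$$H^*_{\text{\'et}}(\mathcal X_{\bar K},\Q_p)=(M_{\Et})^{\phi_0=1}\subset V(M).$$
So the image of inertia under $\rho$ is either finite or a group as in Theorem \ref{T1.1}.

Let $G\subset\GL_r(\Z_p)$ be a closed subgroup of dimension $d$, with Lie algebra $\g$. Let $G_n$ be its image modulo $p^n$, and let $\Lambda_*$ be the lattice of integral matrices in $\g$. For $n\gg0$ the kernel of $G\to G_n$ is $\exp(p^n\Lambda_*)$. So $|G_n|$ is a constant rational multiple of $p^{dn}$. By the Hurwitz formula and Hilbert's formula for the different \cite[IV]{Se}, for $n\gg0$,
\begin{equation}\label{E5.1}
2g_n-2=\gamma\,p^{Dn}\Big(2g_0-2+\sum_x\big(1-|G_{x,n}|^{-1}+I_{x,n}\big)\Big).
\end{equation}
Here $\gamma>0$ is rational, $G_x$ is the image of inertia at $x$, and
$$I_{x,n}=\int_0^\infty\big(1-|G_{x,n}^{(v)}|^{-1}\big)\,dv.$$
A place with $d_x=0$ contributes a constant to the sum. Fix a place with $d=d_x>0$, drop the index $x$, and use the notation of Theorem \ref{T1.1}. Write the weights as $i_1/h\leqslant\dots\leqslant i_d/h$.

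\begin{Lem}\label{L5.1}
There are integers $c_{jl}$ such that, for all large $m$ and $n$, the group $G_n^{(v_{m,j})}$ has order $p^{f_j(m,n)}$, where
$$f_j(m,n)=\sum_{l=1}^d\max(0,\ n-Ni_lm-c_{jl}).$$
\end{Lem}

\begin{proof}
On a small lattice the exponential preserves Haar measure. So the order equals the index of $\theta^{Nm}\Lambda_j\cap p^n\Lambda_*$ in $\theta^{Nm}\Lambda_j$. Consider the matrix of $\theta^{Nm}$ with respect to bases of $\Lambda_j$ and $\Lambda_*$. Each of its minors is a fixed linear combination of powers of $p^m$. So it either vanishes identically or has a valuation which is eventually affine in $m$. Hence the valuations of the elementary divisors are eventually affine in $m$. They differ from $Ni_lm$ by $O(1)$, so they equal $Ni_lm+c_{jl}$.
\end{proof}

The largest break of $G_n$ is $v_{m,j}$ for the last pair $(m,j)$ with $f_j(m,n)>0$. For large $n$, replacing $n$ by $n+Ni_1$ replaces this pair by $(m+1,j)$. This proves Cor.\,\ref{C1.2}, since the lemma holds for any embedded group as in Theorem \ref{T1.1}. Up to the largest break the integrand of $I_n$ lies in $[1/2,1]$, and beyond it the integrand is $0$. So $I_n$ has the exact order $p^{nh/i_1}$. By \eqref{E5.1}, this gives the last statement of Theorem \ref{T1.3}.

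We now compute $I_n$ exactly. Enlarge $m_0$ so that Lemma \ref{L5.1} applies for $m\geqslant m_0$, and so that the break preceding $v_{m_0,1}$ is $v_{m_0-1,\ell}$. On $(0,v_{m_0-1,\ell}]$ the filtration takes finitely many values, all of them open. This interval contributes a rational combination of $1$ and $p^{-dn}$.

The interval between $v_{m,j}$ and the preceding break has length $\alpha_jq^{Nm}+\beta_j$. Here $\alpha_j,\beta_j\in\Q$, and $\sum_j\beta_j=0$ because the $\beta_j$ are the cyclic differences of the $b_j$. For $i\in\{i_1,\dots,i_d\}$ put $m(i)=\lfloor n/(Ni)\rfloor$. Choose a constant $u$ such that all $f_j(m,n)$ vanish for $m>m(i_1)+u$. The remaining part of $I_n$ is
$$\sum_{m=m_0}^{m(i_1)+u}\sum_j(\alpha_jq^{Nm}+\beta_j)\ -\sum_{m=m_0}^{m(i_1)+u}\sum_j(\alpha_jq^{Nm}+\beta_j)\,p^{-f_j(m,n)}.$$

Write $n=n'+n_0$, where $n_0$ is fixed and $n'$ runs over the large multiples of $N\cdot h!$. Then $m(i)-n'/(Ni)$ is constant. Since $\sum_j\beta_j=0$, the first sum is a rational combination of $1$ and $p^{n'h/i_1}$.

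Cut the range of the second sum at the points $m(i)$, and set aside a sufficiently large but bounded number of terms around each of them. On each remaining segment, $f_j$ is an affine function of $(m,n)$ which is strictly decreasing in $m$. So the terms with $\alpha_j$ and the terms with $\beta_j$ form geometric progressions with fixed rational ratios greater than $1$. The sum of such a progression is a fixed rational combination of its first and last terms.

It follows that the second sum is a fixed rational combination of the values of $p^{-f_j}$ and $q^{Nm}p^{-f_j}$ at $m=m_0$ and at finitely many points $m(i)+\mathrm{const}$. At $m_0$ these values are constant multiples of $p^{-dn'}$. At $m(i)+\mathrm{const}$ they are constant multiples of
$$p^{-\eta(s)n'}\quad\text{and}\quad p^{(1/s-\eta(s))n'},\qquad s=i/h.$$
All these constants are rational, and $\eta(i_1/h)=0$.

Substituting into \eqref{E5.1}, we obtain the list of exponents $\alpha$ in Theorem \ref{T1.3}. They are rational, and they are non-negative because $\eta_x(s)\leqslant d_x\leqslant D$. Take for the global period a common multiple of the numbers $N\cdot h!$ attached to the places with $d_x>0$. Its product with each $\alpha$ is an integer. This gives the polynomials $P_j$ and completes the proof of Theorem \ref{T1.3}.

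\begin{thebibliography}{99}

\bibitem{AS} A.\,Abbes, T.\,Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem{Ab} V.\,Abrashkin, \emph{Ramification filtration and differential forms}, arXiv preprint, 2021.

\bibitem{Bh} T.\,Bhatnagar, \emph{Local monodromy of unit root $F$-isocrystals from Shimura varieties}, arXiv:2607.10054.

\bibitem{Bo} A.\,Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{Ch} C.-L.\,Chai, \emph{Local monodromy for deformations of one dimensional formal groups}, J. Reine Angew. Math. \textbf{524} (2000), 227--238.

\bibitem{CT} B.\,Chiarellotto, N.\,Tsuzuki, \emph{Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points}, Doc. Math. \textbf{16} (2011), 33--69.

\bibitem{DA} M.\,D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023), 619--656.

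\bibitem{De} P.\,Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.

\bibitem{DDMS} J.\,Dixon, M.\,du Sautoy, A.\,Mann, D.\,Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{DK} V.\,Drinfeld, K.\,Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017), 131--192.

\bibitem{Fo} J.-M.\,Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990, 249--309.

\bibitem{Gr} B.\,Gross, \emph{Ramification in $p$-adic Lie extensions}, Ast\'erisque \textbf{65} (1979), 81--102.

\bibitem{Ig} J.\,Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968), 96--106.

\bibitem{Il} L.\,Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 501--661.

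\bibitem{dJ} A.\,J.\,de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998), 301--333.

\bibitem{Ka} N.\,Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979), 113--163.

\bibitem{Ke1} K.\,Kedlaya, \emph{Descent theorems for overconvergent $F$-crystals}, Ph.D. thesis, MIT, 2000.

\bibitem{Ke2} K.\,Kedlaya, \emph{A $p$-adic local monodromy theorem}, Ann. of Math. \textbf{160} (2004), 93--184.

\bibitem{Ke3} K.\,Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in: Geometric aspects of Dwork theory, de Gruyter, 2004, 819--835.

\bibitem{KW} M.\,Kosters, D.\,Wan, \emph{Genus growth in $\Z_p$-towers of function fields}, Proc. Amer. Math. Soc. \textbf{146} (2018), 1481--1494.

\bibitem{KM1} J.\,Kramer-Miller, \emph{The monodromy of $F$-isocrystals with logarithmic decay}, arXiv:1612.01164.

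\bibitem{KM2} J.\,Kramer-Miller, \emph{The monodromy of unit-root $F$-isocrystals with geometric origin}, Compos. Math. \textbf{158} (2022), 334--365; arXiv:1812.02803.

\bibitem{Sen} S.\,Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. \textbf{17} (1972), 44--50.

\bibitem{Se} J.-P.\,Serre, \emph{Local fields}, Springer, 1979.

\bibitem{Ts1} N.\,Tsuzuki, \emph{Finite local monodromy of overconvergent unit-root $F$-isocrystals on a curve}, Amer. J. Math. \textbf{120} (1998), 1165--1190.

\bibitem{Ts2} N.\,Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023), 39--109.

\bibitem{Wa} D.\,Wan, \emph{Class numbers and $p$-ranks in $\Z_p^d$-towers}, J. Number Theory \textbf{203} (2019), 139--154; arXiv:1712.02906.

\end{thebibliography}

\end{document}
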